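# Negative differential mobility of a driven tracer in the symmetric exclusion process

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a tracer pulled by a constant force through the symmetric exclusion process on $\mathbb Z^d$, $d\ge2$. At every density and every non-zero force we prove a functional central limit theorem, show that the velocity is infinitely differentiable, and identify its derivative as a Gaussian covariance. We then prove that a stronger force can slow the tracer down, and locate the onset of this effect at low density $\rho$. At large forces the velocity decreases or increases according to whether the jump rate of the surrounding particles is below or above $(1+o(1))\sqrt\rho/(2d-2)$.

*Mathematics Subject Classification.* 60K35, 60K05, 60F17, 82C22.
*Key words and phrases.* Exclusion process, driven tracer, differential mobility, renewal structure.

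## 1 Introduction

This paper concerns the response of a tracer in a lattice gas to the force applied to it. We show that its velocity is a smooth function of the force, and determine the sign of the derivative, called the *differential mobility*, at low density and large force.

A strong force presses the tracer against the particles in front of it and prevents it from stepping around them. Simulations and approximate theories [3, 4, 7] predict that, in a slow medium, this makes the differential mobility negative. The medium is difficult to handle because it conserves particles, relaxes slowly, and is driven out of equilibrium by the tracer itself.

The model is as follows. Let $d\ge2$ and $\mathcal U=\{\pm e_1,\dots,\pm e_d\}$. The tracer starts at the origin, and the other sites of $\mathbb Z^d$ are occupied by *bath particles* independently with probability $\rho$. Each bath particle attempts a jump to each neighbouring site at rate $\gamma$. The tracer attempts a jump by $e\in\mathcal U$ at rate $q(e)\ge0$. Jumps to occupied sites are suppressed. Write $X_t$ for the position of the tracer and $N^e_t$ for its number of attempts in direction $e$.

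**Theorem 1.1.** *Suppose that $\rho\in[0,1)$, $\gamma>0$ and $\sum_e q(e)e\ne0$.*

1. *There is a deterministic $v=v(q,\rho,\gamma)\ne0$ such that $X_t/t\to v$ a.s. The process*
$$n^{-1/2}\big(X_{nt}-ntv,\ (N^e_{nt}-ntq(e))_{e\in\mathcal U}\big)_{t\ge0}$$
*converges in law to a centred Brownian motion $(\mathcal X,\mathcal N)$.*
2. *The function $v$ is infinitely differentiable, including at the boundary points where $\rho$ or some of the rates $q(e)$ vanish.*
3. *If every $q(e)$ is positive, then $\mathcal X$ is non-degenerate and*
$$q(e)\,\frac{\partial v}{\partial q(e)}=E[\mathcal X_1\mathcal N_1^e].$$

A force $F>0$ along the first axis corresponds to the rates
$$q_F(e)=\frac{\exp(F\,e\cdot e_1)}{2\cosh F+2d-2}.$$
Put $\upsilon(F)=v(q_F,\rho,\gamma)\cdot e_1$, which will be seen to be positive, and
$$\gamma_c=\frac{\sqrt\rho}{2d-2}.$$
Our main result is the following estimate of the differential mobility.

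**Theorem 1.2.** *Fix $K\ge1$. There are $C,\varepsilon_0>0$ such that, whenever $0<\rho,\gamma\le\varepsilon_0$ and $\mathrm e^{-F}\le K\gamma$,*
$$\left|\frac{\mathrm e^F\upsilon'(F)}{(2d-2)\,\upsilon(F)^2}-1+\Big(\frac{\gamma_c}{\gamma+\mathrm e^{-F}}\Big)^2\right|\le C(\rho+\gamma^2)^{1/8}\Big(1+\frac{\gamma_c^2}{\gamma^2}\Big).$$

**Corollary 1.3.** *Fix $\varepsilon\in(0,1)$ and $\Gamma<\infty$. The following hold for all sufficiently small $\rho>0$.*

1. *If $\gamma\le(1-\varepsilon)\gamma_c$, then $\upsilon'(F)<0$ on the half-line $\mathrm e^{-F}\le\varepsilon\gamma/2$.*
2. *If $(1+\varepsilon)\gamma_c\le\gamma\le\Gamma$, then $\upsilon'(F)>0$ for all large $F$.*

If $\gamma=\kappa\gamma_c$ with $\kappa\in(0,1)$ fixed, Theorem 1.2 also locates a change of sign at $\mathrm e^{-F}=(1-\kappa+o(1))\gamma_c$. We do not prove that $\upsilon$ is increasing at *all* forces in case 2, nor do we determine the sign of $\upsilon'$ at high density.

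The scale $\gamma\asymp\sqrt\rho$ was predicted by Bénichou, Illien, Oshanin, Sarracino and Voituriez [7] from a trapping heuristic. The closest rigorous result that we know is due to Andres, Gantert, Schmid and Sousi [1]. They show that the speed of a biased walk on dynamical percolation is eventually increasing or eventually decreasing according to the sign of $\mu^2-p(1-p)$, where $\mu$ is the refresh rate and $p$ the density of open edges. Their environment mixes exponentially fast and is unaffected by the walk.

For a tracer in the exclusion process, the central limit theorem without a force goes back to Kipnis and Varadhan [12]. Loulakis [14] proved the Einstein relation, which concerns vanishing forces, for $d\ge3$. Landim, Olla and Volchan [13] treated $d=1$ and conjectured ballistic motion for $d\ge2$; see also [17]. Here the law of large numbers serves to define the mobility, and our interest is in the fluctuations and the dependence on the force. We know of no published proof of a central limit theorem, of differentiability, or of negative differential mobility at a fixed force in $d\ge2$. In particular, Theorem 1.1 shows that the superdiffusive behaviour found in [6] for dense planar baths does not persist in the scaling limit.

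Our strategy is that of Bowditch and Tokushige [8] for Galton–Watson trees (see also [5]). One combines a renewal structure, moment bounds on regeneration times that are *uniform in the parameters*, and a Girsanov formula. In our setting the formula reads
$$E_{q'}[\Phi]=E_q\Big[\Phi\prod_{e}\big(q'(e)/q(e)\big)^{N^e_t}\,\mathrm e^{-(q'(e)-q(e))t}\Big]\tag{1.1}$$
for positive $q$ and $\Phi$ determined by time $t$. For Theorem 1.2 the bounds must stay uniform as the tracer becomes infinitely faster than the bath. They then allow us to differentiate an asymptotic expansion of the velocity.

Our regeneration times follow the scheme of [16], and are only approximate, as in [9]. Renewal structures for walks on an autonomous one-dimensional exclusion process were built in [2, 11], and [11] also controls the density through the heat equation. Exponential weights like that of Section 6 appear in the study of fronts [10]. Limit theorems are deduced from approximate additivity in [15].

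Section 2 sets up the renewal structure and states the uniform estimates. Assuming these, we prove Theorem 1.1 in Section 3 and Theorem 1.2 in Section 4. The estimates themselves occupy Sections 5 and 6.

## 2 Renewal structure of the driven tracer

A change of time gives $v(q,\rho,\gamma)=\gamma\,v(q/\gamma,\rho,1)$, so from now on the bath rate is $1$.

We work in the frame of the tracer and reveal occupation variables only when they are needed. Let $\mathbb Z^d_*=\mathbb Z^d\setminus\{0\}$. For a function $\zeta$ on $\mathbb Z^d_*$, set $(\pi_e\zeta)(y)=\zeta(y+e)$ for $y\ne-e$, and $(\pi_e\zeta)(-e)=\zeta(e)$.

The *inputs* are independent Poisson processes. Each bond of $\mathbb Z^d_*$ *rings* at rate $1$, and *attempts* $(e,1)$ and $(e,0)$ arrive at rates $\rho q(e)$ and $(1-\rho)q(e)$. The state $\zeta_t\in\{0,1,*\}^{\mathbb Z^d_*}$ evolves as follows.

- A ring exchanges the values at the ends of the bond.
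- At an attempt $(e,\iota)$, a value $*$ at $e$ is first replaced by $\iota$. If the value at $e$ is then $0$, the tracer jumps by $e$ and $\zeta$ becomes $\pi_e\zeta$.

Sites with a value other than $*$ are *revealed*, and those with value $1$ are *obstacles*. In the original model, the occupation variables that the tracer has not inspected remain i.i.d. given the past. Hence, starting from $\zeta\equiv*$, the pair $(X,N)$ has the law described in Section 1. We give each site a *label* at time $0$, and move the labels by the same permutations as the values.

We treat two families of models together. Each comes with a unit vector $\ell$, a half-space $H$, an initial state $\zeta^\circ$ and a weight $\omega$.

**Regime I.** The parameter $(q,\rho)$ ranges over a small closed box, which is a neighbourhood in $[0,\infty)^{\mathcal U}\times[0,1)$ of a given point with $\sum_eq(e)e\ne0$. We take $\zeta^\circ\equiv*$, $\omega\equiv1$ and $H=\{y:\ell\cdot y\le-r\}$. The box, $\ell$ and $r\ge2$ are chosen in Sections 5 and 6.

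**Regime II.** Fix $K\ge1$, and let $A\ge A_0$ and $0<\rho\le1/A_0$, where $A_0=A_0(K,d)$ is large. The parameter is $s\in[0,K]$, and $q=Aq_F$ with $\mathrm e^{-F}=s/A$. Explicitly, for $j\ge2$,
$$q(e_1)=\frac AD,\quad q(\pm e_j)=\frac sD,\quad q(-e_1)=\frac{s^2}{AD},\qquad D=1+\frac{(2d-2)s}{A}+\frac{s^2}{A^2}.$$
We may assume $D\le2$ and $\rho\le1/2$. We call $e_1$ the *forward* direction and $\pm e_j$ the *lateral* directions. The tracer is *blocked* if $\zeta(e_1)=1$. We take $\ell=e_1$, $H=\{y:y_1\le-2\}$ and
$$\omega(\zeta)=1+A\,\mathbf 1_{\{\zeta(e_1)\ne1\}}.$$
The state $\zeta^\circ$ equals $0$ at $-e_1$ and $*$ elsewhere. This conditions the model on an event of positive probability, so it does not affect the velocity.

We write $P$ for the law started from $\zeta^\circ$. **All constants are uniform in the parameter and, in Regime II, in $A$ and $\rho$.** The symbol $O(n^{-\infty})$ denotes a quantity bounded by $C_kn^{-k}$ for every $k$. An event indexed by $n$ is *overwhelming* if it fails with probability $O(n^{-\infty})$.

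Define the *clock* $\Theta_t=\int_0^t\omega(\zeta_u)\,du$ and its inverse $T_u$, so that $T_u\le u$. The *effective events* are the rings of bonds touching $\mathcal U$ and the attempts, except for forward attempts made while blocked in Regime II. Their intensity is at most $C\omega$. In clock time they are therefore dominated by a Poisson process of bounded rate.

**Definition 2.1.**

1. An *observable* is a process
$$G_t=\int_0^t g(\zeta_u)\,d\Theta_u+\sum_{u\le t}g_{i(u)}(\zeta_{u-}).$$
The sum runs over effective events, and $i(u)$ is the type of the event. The functions $g,g_i$ are bounded by a constant, depend only on $\zeta|_{\mathcal U}$, and do not involve the parameter.
2. A time $t$ is *clear* if $\zeta_t=\zeta^\circ$ outside $H$.
3. $R$ is the first time at which a label started in $H$ lies in $\mathcal U$. We set $\Theta_\infty=\infty$.

Examples of observables are $X_t$, $\Theta_t$ and $t$, and in Regime I also $N^e_t$. The next proposition is proved in Sections 5 and 6.

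**Proposition 2.2.** *In both regimes there is $c>0$ for which the following hold.*

1. *The event $\ell\cdot X_{T_n}\ge cn$ is overwhelming.*
2. *We have $P(R=\infty)\ge1/2$ and $P(n<\Theta_R<\infty)=O(n^{-\infty})$.*
3. *With overwhelming probability, at least $cn$ of the intervals $[T_j,T_{j+1})$, $0\le j<n$, contain a clear time.*

Suppose that $S$ is a clear stopping time. Start a copy from $\zeta^\circ$ using the inputs after $S$, and let $R^{(S)}$ be its value of $R$. Until $R^{(S)}$, the copy and the original process differ only on labels that were in $H$ at time $S$. They therefore have the same increments for every observable.

Fix an integer $L\ge1$ and let $S_1$ be the first clear time not before $T_L$. Given $S_k$, put $R_k=S_k+R^{(S_k)}$. If $R_k<\infty$, let $S_{k+1}$ be the first clear time at which $\Theta\ge\Theta_{R_k}+1$. Otherwise put $S_{k+1}=\infty$ and define the *regeneration time* $\tau=S_k$. Write $\sigma=\Theta_\tau\ge L$, and
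$$Q=P(\,\cdot\mid R=\infty),\qquad \hat P=P(\,\cdot\mid\Theta_R>L)\le2P.$$

**Lemma 2.3.** *For $n\ge CL$ we have $P(\sigma>n)=O(n^{-\infty})$. Under both $P$ and $\hat P$, the inputs shifted by $\tau$ have law $Q$ and are independent of the history up to $\tau$. Moreover, $\|Q-\hat P\|_{\rm TV}=O(L^{-\infty})$.*

*Proof.* Let $\Xi$ be the sum of $\Theta_{R_k}-\Theta_{S_k}+3$ over those $k$ with $R_k<\infty$. By the strong Markov property and Proposition 2.2(2), $\Xi$ is a geometric sum with bounded moments of all orders. On $\{\sigma>n\}$, at most $L+\Xi$ of the first $n$ unit clock intervals contain a clear time. The first claim now follows from Proposition 2.2(3).

The event $\{\Theta_R>L\}$ is determined by time $T_L\le S_1$. Hence the second claim follows from the strong Markov property at each $S_k$. The last claim is a consequence of Proposition 2.2(2). ∎

The same use of the Markov property gives, for bounded adapted $\Phi$,
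$$\sum_kE\big[\Phi_{S_k};\,S_k<\infty,\ \Theta_R>L\big]=\frac{P(\Theta_R>L)}{P(R=\infty)}\,\hat E[\Phi_\tau].\tag{2.1}$$
This lets us pass from $\tau$, which is not a stopping time, to stopping times.

## 3 Expressions for the derivatives of the velocity

### 3.1 Limit theorems for observables

For a vector $G$ of observables, put $Z_u=G_{T_u}$ and
$$z_L=\frac{\hat E[G_\tau]}{\hat E[\sigma]},\qquad\Sigma_L=\frac{\hat E\big[(G_\tau-z_L\sigma)^{\otimes2}\big]}{\hat E[\sigma]}.$$

**Proposition 3.1.** *There are $z$ and $\Sigma$ with $z_L=z+O(L^{-\infty})$ and $\Sigma_L=\Sigma+O(L^{-\infty})$. Moreover,*
$$|E[Z_n]-nz|\le Cn^{3/10},\qquad |n^{-1}\mathrm{Cov}(Z_n)-\Sigma|\le Cn^{-3/20}.\tag{3.1}$$
*We have $Z_u/u\to z$ a.s., and $n^{-1/2}(Z_{nt}-ntz)$ converges in law to a Brownian motion with covariance $\Sigma$.*

*Proof.* Build a process $Z^L$ by concatenating independent blocks. Block $0$ has the law of $(Z_u)_{u\le\sigma}$ under $P$, and the later blocks have its law under $\hat P$. Apply Lemma 2.3 repeatedly, replacing $Q$ by $\hat P$ each time. This shows that the laws of $Z$ and $Z^L$ on $[0,n]$ are within total variation distance $n\cdot O(L^{-\infty})$.

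Let $\sigma_i$ be the length of block $i$, and let $D_i$ be its increment minus $z_L\sigma_i$. Let $B_i$ be $\sigma_i$ plus the total variation of the path in the block. Lemma 2.3 and Poisson domination give $\|B_i\|_p\le C_pL$. Hence $|z_L|\le C$ and $|\Sigma_L|\le CL$.

If clock time $n$ lies in block $\nu$, then $\nu\le n$ is a stopping time for the sequence of blocks, and
$$\Big|Z^L_n-nz_L-\sum_{i=1}^{\nu}D_i\Big|+\Big|n-\sum_{i=1}^\nu\sigma_i\Big|\le C\max_{i\le n}B_i .\tag{3.2}$$
The right side has $L^4$ norm at most $CLn^{1/4}$. By Wald's identities, $\sum_{i=1}^\nu D_i$ is centred and has covariance $(n+O(Ln^{1/4}))\Sigma_L$.

Suppose that $L\le n\le L^k$. The fourth moments of $Z_n$ and $Z^L_n$ are polynomially bounded in $L$, so we can transfer these estimates to $Z$:
$$|n^{-1}E[Z_n]-z_L|\le C_kLn^{-3/4},\qquad|n^{-1}\mathrm{Cov}(Z_n)-\Sigma_L|\le C_kL^2n^{-1/4}.$$
Compare $L$ with $L'\in[L,2L]$ at $n=L^k$, with $k$ arbitrarily large. We obtain
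$$|z_L-z_{L'}|+|\Sigma_L-\Sigma_{L'}|=O(L^{-\infty}),$$
which proves the first claim. The choice $L=\lceil n^{1/20}\rceil$ gives (3.1). The strong law follows along the squares from Chebyshev's inequality, and between squares from Poisson domination.

For the last claim, keep $L=\lceil n^{1/20}\rceil$. Then $n(z_L-z)\to0$ and the total variation error vanishes. The bound (3.2) holds at all times in $[0,n]$, and its right side is $o(\sqrt n)$ in probability. By Kolmogorov's inequality, the number of blocks completed by time $nt$ is $(t+o(1))n/\hat E[\sigma]$ in probability, uniformly for $t\le1$. Finally, $(n/L)\hat E|D_1|^4/n^2\to0$. The invariance principle for triangular arrays under Lyapunov's condition now applies. ∎

### 3.2 The Girsanov formula

Let $\Phi$ be a bounded function of the inputs on $[0,n]$. Given the numbers of attempts of each type, the law of the inputs does not depend on the rates. So the rates enter $E[\Phi]$ only through Poisson weights, as in (1.1). The Poisson weights $p_\lambda(j)$ satisfy $\partial_\lambda p_\lambda(j)=p_\lambda(j-1)-p_\lambda(j)$. Any $j$-th derivative of $E[\Phi]$ in the attempt rates is therefore bounded by $(2n)^j\|\Phi\|_\infty$, even where a rate vanishes.

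In both regimes, all derivatives of positive order of the rates with respect to the parameter are uniformly bounded. Thus, as a function of the parameter,
$$\|E[\Phi]\|_{C^j}\le C_jn^j\|\Phi\|_\infty,\qquad n\ge1.\tag{3.3}$$
We also use the Landau–Kolmogorov inequality on a fixed box:
$$\|f\|_{C^j}\le C\|f\|_\infty^{1-j/k}\|f\|_{C^k}^{j/k},\qquad j\le k.\tag{3.4}$$

**Proposition 3.2.** *The limit $z$ is a smooth function of the parameter, and $\|z\|_{C^j}\le C_j$ for every $j$.*

*Proof.* Put
$$\Phi^G_L=\sum_kG_{S_k}\mathbf 1\{\Theta_{S_k}\le L^2,\ |G_{S_k}|\le L^3,\ \Theta_R>L\}.$$
This is a function of the inputs on $[0,L^2]$ that does not involve the parameter. It has at most $L^2$ non-zero terms, so it is bounded by $L^5$.

By (2.1), Lemma 2.3 and Proposition 3.1, for large $L$ we have $E[\Phi^\Theta_L]\ge1$ and
$$\tilde z_L:=E[\Phi_L^G]\big/E[\Phi_L^\Theta]=z+O(L^{-\infty}).$$
By (3.3), each $C^j$ norm of $\tilde z_L$ is polynomially bounded in $L$. Hence (3.4) gives $\|\tilde z_{2L}-\tilde z_L\|_{C^j}=O(L^{-\infty})$ for every $j$. Summing over dyadic $L$ completes the proof. ∎

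### 3.3 The proof of Theorem 1.1

We use Regime I, where $\Theta_t=t$. Propositions 3.1 and 3.2 with $G=(X,N)$ give parts 1 and 2, and Proposition 2.2(1) gives $\ell\cdot v>0$. For the rates $q_F$, the vector chosen in Section 5 is $\ell=e_1$, so $\upsilon(F)>0$.

Suppose that all rates are positive, and write $\partial=\partial/\partial q(e)$. Differentiating (1.1) gives
$$q(e)\,\partial E[X_n]=\mathrm{Cov}(X_n,N^e_n),$$
$$q(e)^2\,\partial^2E[X_n]=E\Big[(X_n-E[X_n])\big((N_n^e-q(e)n)^2-N^e_n\big)\Big].$$
By (3.1) and the Cauchy–Schwarz inequality, the second expression is $O(n^{3/2})$. So $f_n=E[X_n]/n-v$ satisfies $|f_n|\le Cn^{-7/10}$ and $|\partial^2f_n|\le Cn^{1/2}$, locally uniformly. Now (3.4) gives $\partial f_n\to0$, and (3.1) yields
$$q(e)\,\partial v=\lim_n n^{-1}\mathrm{Cov}(X_n,N_n^e)=E[\mathcal X_1\mathcal N^e_1].$$
The non-degeneracy of $\mathcal X$ is Lemma 6.3 below. ∎

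## 4 The sign of the mobility at low density

Throughout this section we work in Regime II and put $\delta=\rho+A^{-2}$. Write $[G]$ for the a.s. limit of $G_t/\Theta_t$, and write $X$ for the first coordinate of the tracer. The velocity is $V=[X]/[t]$. Since $[X]\ge c$, Proposition 3.2 gives
$$\|1/V\|_{C^{10}[0,K]}\le C.\tag{4.1}$$
It will therefore suffice to expand $1/V$ itself with a polynomially small error.

An *escape* is an event, occurring while the tracer is blocked, that is either a lateral jump of the tracer or a ring of one of the $2d-2$ lateral bonds at $e_1$. We use the following observables:

- $G^{\rm bl}$ and $G^{\rm un}$ are the times spent blocked and unblocked;
- $J^+$ and $J^-$ count the jumps by $e_1$ and by $-e_1$;
- $G^{\rm new}$ counts the obstacles revealed by forward attempts;
- $G^{\rm esc}$ counts the escapes;
- $G^{\rm two}$ is the time spent with at least two obstacles in $\mathcal U$;
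- $G^{\rm old}$ is the clock time spent with $\zeta(e_1)=0$.

**Lemma 4.1.** *We have $|[G^{\rm esc}]-[G^{\rm new}]|+[G^{\rm two}]\le C\delta^{5/4}$ and $[G^{\rm old}]\le C\delta^{1/4}$.*

*Proof.* Take $L=\lceil\delta^{-1/100}\rceil$ and $n=L^2$. Let $\mathcal A$ be the overwhelming event that $\sigma\le n$ and that at most $Cn$ effective events occur by time $T_n$. Proposition 3.1 and $\hat P\le2P$ show that every observable satisfies
$$|[G]|\le Cn\,P(\mathcal A,\ G_\tau\ne0)+C\delta^2.\tag{4.2}$$

A *disturbance* is a non-forward attempt, or a ring of a bond touching a revealed site, that occurs while the tracer is unblocked. As long as at most $Cn$ sites are revealed, disturbances have intensity at most $Cn/A$ in clock time. Obstacles are revealed with intensity at most $C\rho$. Events that do both have intensity at most $C\rho/A$. Consequently, on $\mathcal A$ and up to time $T_n$:

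- the probability of revealing an obstacle or having a disturbance is at most $Cn^2\delta^{1/2}$;
- the probability of revealing two obstacles, or of revealing one and having a disturbance, is at most $Cn^3\delta^{3/2}$.

With no obstacle and no disturbance, the tracer runs along the axis through unrevealed sites, so $G^{\rm old}_\tau=0$. With no obstacle, or with one obstacle and no disturbance, we claim that $G^{\rm two}_\tau=0$ and $G^{\rm esc}_\tau=G^{\rm new}_\tau$.

Only the last equality, in the case of one obstacle, needs an argument. The obstacle is revealed at $e_1$, since a non-forward attempt before it would be a disturbance. Until the first escape it stays at $e_1$ or $2e_1$. Indeed, an axial ring or a backward jump can take it to $2e_1$, and the next forward attempt then brings it back. After the escape it is off the axis and the tracer is unblocked. Without a disturbance this never changes, so there is no second escape. Finally, $\tau$ is clear, so it cannot fall between the revelation of the obstacle and the escape.

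The lemma now follows from (4.2), because $n^4\le C\delta^{-1/4}$. ∎

**Proposition 4.2.** *Uniformly in $s\in[0,K]$,*
$$\frac1V=\frac1A+\frac{(2d-2)s}{A^2}+\frac{\rho}{(2d-2)(1+s)}+O(\delta^{5/4}).$$

*Proof.* A counting observable differs from its compensator by a martingale with bracket at most $C\Theta_t$. This martingale is $o(\Theta_t)$ a.s. With $a=q(e_1)$, computing the compensators gives
$$\begin{aligned}
[J^+]+[G^{\rm new}]&=a[G^{\rm un}],\\
[G^{\rm new}]&=\rho\big(a[G^{\rm un}]+O([G^{\rm old}])\big),\\
[G^{\rm esc}]&=(2d-2)\big(1+q(e_2)\big)[G^{\rm bl}]+O\big(\rho[G^{\rm bl}]+[G^{\rm two}]\big),\\
[J^-]&\le K^2[t]/A .
\end{aligned}$$

The definition of the clock gives $[G^{\rm un}]\le1/A$. Together with Lemma 4.1, the second and third lines then give $[G^{\rm new}]+[G^{\rm bl}]\le C\delta$. Hence $[t]\le C\delta^{1/2}$ and $[J^-]\le C\delta$.

Since $[X]=[J^+]-[J^-]$, the first line becomes $a[G^{\rm un}]=[X]+O(\delta)$. The second gives $[G^{\rm new}]=\rho[X]+O(\delta^{5/4})$. Using Lemma 4.1 again and $q(e_2)=s+O(1/A)$, we obtain
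$$[G^{\rm un}]=\frac{[X]}a+O(\delta^{3/2}),\qquad[G^{\rm bl}]=\frac{\rho\,[X]}{(2d-2)(1+s)}+O(\delta^{5/4}).$$
Add these identities, divide by $[X]\ge c$, and substitute $1/a=D/A$. ∎

*Proof of Theorem 1.2.* The error term in Proposition 4.2 is bounded in $C^{10}[0,K]$ by (4.1). By (3.4), its derivative is $O(\delta^{9/8})$. Therefore
$$\frac{d}{ds}\frac1V=\frac{2d-2}{A^2}-\frac{\rho}{(2d-2)(1+s)^2}+O(\delta^{9/8}).$$
Now take $A=1/\gamma$ and $s=\mathrm e^{-F}/\gamma$. Then $\upsilon=\gamma V$, and the left side equals $\gamma^2\mathrm e^F\upsilon'(F)/\upsilon(F)^2$. Dividing by $(2d-2)\gamma^2$ gives the theorem. ∎

*Proof of Corollary 1.3.* Theorem 1.2 gives part 1. It also gives part 2 for $\gamma\le\gamma_1$, where $\gamma_1=\gamma_1(\varepsilon)>0$ is small. For $\gamma\in[\gamma_1,\Gamma]$, regard $\upsilon$ as a function of $(\mathrm e^{-F},\rho,\gamma)$. By Theorem 1.1(2) it is smooth up to $\mathrm e^{-F}=\rho=0$. There the tracer is free, and the derivative in $\mathrm e^{-F}$ equals $-(2d-2)$. Continuity and compactness finish the proof. ∎

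## 5 Uniform bounds on the displacement

In this section we prove Proposition 2.2(1). Let $\xi_t\in\{0,1\}^{\mathbb Z_*^d}$ be the full configuration seen from the tracer, with filtration $(\mathcal G_t)$, and let $J_t$ count all jumps of the tracer. Let $\mathcal V=\mathcal V(r_0)$ be the set of configurations with a vacant site $y$ satisfying $0<|y|\le r_0$.

We first show that the tracer cannot build a lasting jam. It affects the bath only by switching off the bonds that touch it, and for $d\ge2$ the effect of this is summable over scales. The constants in the next lemma do not depend on the tracer's rates.

**Lemma 5.1.** *Let $M\ge1$ and $\rho\le\rho_1<1$. There is $r_0=r_0(M,\rho_1,d)$ such that, with overwhelming probability,*
$$\int_0^n\mathbf 1_{\mathcal V}(\xi_t)\,dt\ge\frac{3n}4-\frac{3J_n}M.$$

*Proof.* Let $\eta_t$ be the bath configuration in the fixed frame, with $\eta_t(X_t)=0$. Jumps of the tracer do not change $\eta$. Let $p_w$ be the kernel of the walk jumping at rate $1$ to each neighbour. For $w\ge1$ we have the standard bounds
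$$\|p_w\|_2^2\le Cw^{-d/2},\qquad\|\nabla p_w\|_\infty\le Cw^{-(d+1)/2},\qquad\|\nabla p_w\|_2^2\le Cw^{-d/2-1}.$$
Fix $u\ge1$ and $t>0$. For $a\in[0,t]$ put
$$h_a(x)=\sum_yp_{u+t-a}(y-x)\,(\eta_a(y)-\rho).$$

Consider an interval $[a,b]$ on which the time index of $p$ stays in $[w,2w]$. By the heat equation, the drift of $h(x)$ comes only from the $2d$ bonds touching the tracer. Its integral over $[a,b]$ is at most $Cw^{(1-d)/2}$. The martingale part has jumps at most $Cw^{-(d+1)/2}$ and predictable bracket at most $Cw^{-d/2}$.

Since $d\ge2$, the Burkholder–Rosenthal inequality bounds the $L^p$ norm of $h_b(x)-h_a(x)$, conditionally on $\mathcal G_a$, by $C_pw^{-1/2}$. Taking $p\ge4d$ and summing $p$-th moments over $x$ gives, conditionally on $\mathcal G_a$ and for every $p$,
$$\Big\|\max_{|x-X_a|\le2Mw}|h_b(x)-h_a(x)|\Big\|_p\le C_{p,M}\,w^{-1/4}.\tag{5.1}$$

Set $w_k=2^ku$, $b_k=t+u-w_k$ and $a_k=\max(b_{k+1},0)$. For each $k\ge0$ with $b_k>0$, let $\Delta_k(t)$ be the maximum in (5.1) for $(a_k,b_k,w_k)$. Let $\Delta_*(t)=\max_{|x|\le M(t+u)}|h_0(x)|$. The initial occupation variables are independent, so in the same way $\|\Delta_*(t)\|_p\le C_{p,M}(t+u)^{-1/4}$.

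Call $t$ *calm* if $J_t-J_a\le M(t-a)$ for all $a\in[0,t]$. By the Hardy–Littlewood maximal inequality, the times in $[0,n]$ that are not calm have measure at most $3J_n/M$. At a calm time, $X_t$ lies in the range of each of the above maxima. Hence
$$|h_t(X_t)|\le\sum_k\Delta_k(t)+\Delta_*(t).$$
On the other hand, if $\xi_t\notin\mathcal V$ then
$$h_t(X_t)\ge\sum_{0<|y|\le r_0}p_u(y)-\rho\ge\frac{1-\rho_1}2,$$
provided that $u$ is large and $r_0$ is large in terms of $u$. It therefore suffices to show that, for large $u$, with overwhelming probability
$$\int_0^n\min\Big(1,\sum_k\Delta_k(t)+\Delta_*(t)\Big)dt\le\frac{(1-\rho_1)n}8.\tag{5.2}$$

For $t\ge\sqrt n$, the sum of $\Delta_*(t)$ and the terms with $w_k>\sqrt n$ has $L^p$ norm at most $C_pn^{-1/8}$. These terms contribute $o(n)$ with overwhelming probability.

Let $\Delta(t)$ be the minimum of $1$ and the sum of the other terms. It is $\mathcal G_t$-measurable. Its conditional mean given $\mathcal G_{(t-2\sqrt n)_+}$ is at most $C_Mu^{-1/4}$. Along each arithmetic progression of step $2\sqrt n$, the differences between $\Delta$ and these conditional means are bounded martingale increments. Their sum has $L^p$ norm at most $C_pn^{1/4}$. Integrating over the starting point gives $C_pn^{3/4}$.

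Thus $\int_0^n\Delta(t)\,dt\le C_Mu^{-1/4}n+o(n)$ with overwhelming probability. This proves (5.2) for large $u$. ∎

**Lemma 5.2.** *In Regime I we can choose the box and a vector $\beta\ne0$ so that, for every $r_0$, there is $c>0$ with*
$$E\Big[\exp\Big(-\beta\cdot X_t+c\int_0^t\mathbf 1_{\mathcal V}(\xi_u)\,du\Big)\Big]\le1\qquad\text{for all }t\ge0.$$

*Proof.* We work in $L^2$ of the Bernoulli product measure. Let $\mathcal L_0$ be the self-adjoint generator of the exchanges on $\mathbb Z^d_*$, and let $\mathcal E(f)=-\langle f,\mathcal L_0f\rangle$. By the Feynman–Kac formula, the expectation equals $\langle1,\mathrm e^{t(\mathcal L+c\mathbf 1_{\mathcal V})}1\rangle$, where
$$\mathcal Lf=\mathcal L_0f+\sum_eq(e)(1-\xi(e))\big(\mathrm e^{-\beta\cdot e}f\circ\pi_e-f\big).$$
This is a bounded perturbation of $\mathcal L_0$. It suffices to prove $-\langle f,\mathcal Lf\rangle\ge c\|\mathbf 1_{\mathcal V}f\|^2$, for then the semigroup is a contraction.

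Put $m_y=\|(1-\xi(y))f\|$ and $m=\max_{e\in\mathcal U}m_e$. Exchanging the ends of a bond $\{y,y'\}$ shows that $|m_y-m_{y'}|\le\sqrt{2\mathcal E(f)}$. Since $\mathbb Z_*^d$ is connected,
$$|m_y-m_{y'}|\le C_{y,y'}\sqrt{\mathcal E(f)}\qquad\text{for all }y,y'.\tag{5.3}$$
The map $\pi_e$ preserves the measure and carries $\{\xi(e)=0\}$ onto $\{\xi(-e)=0\}$. The Cauchy–Schwarz inequality therefore gives
$$-\langle f,\mathcal Lf\rangle\ge\mathcal E(f)+\sum_eq(e)\big(m_e^2-\mathrm e^{-\beta\cdot e}m_em_{-e}\big).\tag{5.4}$$

Consider first the given point $q$ around which the box is built. If $q(e_i)$ and $q(-e_i)$ are both positive, take $\beta_i=\frac12\log(q(e_i)/q(-e_i))$. If both vanish, take $\beta_i=0$. Otherwise take $\beta_i=\pm b$, with the sign of the direction whose rate is positive. The right side of (5.4) is then at least
$$\mathcal E(f)+\sum_{i=1}^d\Big(\sqrt{q(e_i)}\,m_{e_i}-\sqrt{q(-e_i)}\,m_{-e_i}\Big)^2-C\mathrm e^{-b}m^2.$$

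For some $i$ we have $q(e_i)\ne q(-e_i)$. By (5.3), the first two terms are therefore at least $c(\mathcal E(f)+m^2)$, with $c$ independent of $b$. Choose $b$ large. A small change of $q$ alters the right side of (5.4) by a small multiple of $m^2$. So $-\langle f,\mathcal Lf\rangle\ge c(\mathcal E(f)+m^2)$ throughout a small box.

Finally, (5.3) gives $\|\mathbf 1_{\mathcal V}f\|^2\le\sum_{0<|y|\le r_0}m_y^2\le C_{r_0}(\mathcal E(f)+m^2)$. ∎

We will use the following consequence of Azuma's inequality twice.

**Remark 5.3.** Cut time, or clock time, into unit intervals. Suppose that from the first moment in an interval at which some condition holds, a given event follows within two units with conditional probability at least $c$. Suppose also that, with overwhelming probability, the condition holds in at least $c'n$ of the first $n$ intervals. Then, with overwhelming probability, the event occurs in at least $c''n$ of them. To see this, apply Azuma's inequality to each residue class of intervals modulo $3$.

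*Proof of Proposition 2.2(1).* In Regime I, the event $J_n\le C_0n$ is overwhelming. Lemma 5.1 with $M=12C_0$ shows that the time spent in $\mathcal V$ is at least $n/2$ with overwhelming probability. Lemma 5.2 and Markov's inequality give the claim with $\ell=\beta/|\beta|$.

In Regime II, there are at most $C_0n$ non-forward attempts by time $n$, with overwhelming probability. Take $M=12(C_0+1)$. By Lemma 5.1, with overwhelming probability either $J_n^+\ge n$ or the time spent in $\mathcal V$ is at least $n/2$.

From any configuration in $\mathcal V$, a forward jump occurs within unit time with probability at least $c$. Indeed, it is enough that there be no non-forward attempt, that a bounded sequence of rings carry a vacancy to $e_1$, and that a forward attempt follow. An earlier forward jump only helps. The proof of Remark 5.3, applied on the second alternative, shows that $J_n^+\ge c_1n$ is overwhelming.

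Forward jumps also have intensity at least $(\omega-1)/4$. By martingale concentration, $J^+_{T_n}\ge(n-T_n)/4-n^{3/4}$ is overwhelming. Considering separately $T_n\ge n/2$ and $T_n<n/2$, we see that $J^+_{T_n}\ge c_2n$ is overwhelming, where $c_2$ does not depend on $A$. Backward attempts have rate at most $K^2/A$, and $T_n\le n$. Taking $A_0\ge4K^2/c_2$ completes the proof. ∎

## 6 The proof of Proposition 2.2

*Proof of Proposition 2.2(2).* Until it first becomes adjacent to the tracer, each label performs a simple random walk in the fixed frame. By part 1 and Poisson domination, with overwhelming probability
$$\ell\cdot X_t\ge cn/2+1\quad\text{and}\quad|X_t|\le Cn-1\qquad\text{for all }t\in[T_n,T_{n+1}].$$
If in addition $n<\Theta_R\le n+1$, then the walk of some label started at $y\in H$ has travelled a distance at least $\max(cn/2,|y|-Cn)$ by time $n+1$. Exponential bounds for the walk, summed over $y$, show that this has probability at most $Cn^d\mathrm e^{-c'n}$.

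Summing over $n$ gives the tail bound, with constants that do not depend on $r$. Fix $n_0$ such that $P(n_0<\Theta_R<\infty)\le1/4$. It remains to make $P(\Theta_R\le n_0)$ small.

In Regime I, up to time $n_0$ the tracer stays within distance $\sqrt r$ of the origin with probability tending to one as $r\to\infty$. The expected number of walks from $H$ that come within distance $\sqrt r+1$ of the origin by that time tends to zero. So we choose $r$ large.

In Regime II, let $A_0\to\infty$. With probability tending to one, no obstacle is revealed by clock time $n_0$, so $T_{n_0}\le n_0/A$. In this short time, with probability tending to one, there is no non-forward attempt. The tracer then stays on a segment $[0,n']e_1$, with probability close to one if $n'$ is a large constant. The neighbourhood of this segment is disjoint from $H$, and the expected number of walks from $H$ that enter it by time $n_0/A$ tends to zero. So we choose $A_0$ large. ∎

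To produce clear times we use the weight
$$W_\theta(\zeta)=\sum_{y:\,\zeta(y)\ne*}\mathrm e^{\theta\,\ell\cdot y}.$$
The next two lemmas show that a clear state can be reached from any state of bounded weight.

**Lemma 6.1.** *In Regime I, for all $\theta,m,\varepsilon>0$ there is $c>0$ with the following property. From any state with $W_\theta\le m$, and for any $t\in[1/3,2]$, with probability at least $c$ there is no attempt in $[0,t]$ and $W_{2\theta}(\zeta_t)\le\varepsilon$. If $\varepsilon<\mathrm e^{-2\theta r}$, the time $t$ is then clear.*

*Proof.* Let $r'$ be large. At most $m\mathrm e^{\theta(r'+1)}$ revealed sites satisfy $\ell\cdot y\ge-r'-1$, and all revealed sites satisfy $\ell\cdot y\le\theta^{-1}\log m$. The slab $\{-r'-1\le\ell\cdot y\le-r'\}$ meets every lattice line parallel to a suitable coordinate axis. As $d\ge2$, we can pair the revealed sites having $\ell\cdot y>-r'$ with distinct unrevealed sites of the slab at bounded distance.

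Each pair can be transposed, leaving the other labels in place, by a bounded number of rings along a path in $\mathbb Z_*^d$. These transpositions produce a state with $W_{2\theta}\le m\mathrm e^{-\theta r'}$. Let $\Lambda$ be the union of the paths. With probability bounded below, there is no attempt in $[0,t]$ and the bonds touching $\Lambda$ perform exactly the prescribed sequence of rings.

Given this event, each label outside $\Lambda$ jumps at rate at most $2d$. The conditional mean of $W_{2\theta}(\zeta_t)$ is therefore at most $C_\theta m\mathrm e^{-\theta r'}$. Choose $r'$ so that this is at most $\varepsilon/2$, and apply Markov's inequality. ∎

**Lemma 6.2.** *In Regime II, for all $\theta>0$ and $m\ge1$ there is $c>0$ such that, from any state with $W_\theta\le m$, a clear time occurs within one unit of clock time with probability at least $c$.*

*Proof.* We use the fixed frame, with the tracer initially at $0$. For a large integer $n_1$, let
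$$\Lambda=\{je_1+ie_2:\ 0\le j\le n_1,\ 0\le i\le\lceil m\rceil\}.$$
Every column of $\Lambda$ with $j\ge1$ contains an unrevealed site. Watch the effective attempts and the rings of bonds touching $\Lambda$. We require that the first of these events carry out the following steps for $j=1,\dots,n_1$, all within clock time $1$:

- if $je_1$ is an obstacle, successive rings in column $j$ bring the nearest unrevealed label of that column to $je_1$;
- an attempt $(e_1,0)$ then moves the tracer to $je_1$.

The rings are required only while the tracer is blocked, when $\omega=1$. So each required event has intensity at least $c\omega$ when it is due. The watched events have total intensity at most $C\omega$. Hence the requirement has probability bounded below.

Given the requirement, the labels outside $\Lambda$ are moved only by bonds that do not touch $\Lambda$, for a time at most $1$. Seen from the final position of the tracer, the revealed ones have conditional mean weight at most $C_\theta m\mathrm e^{-\theta n_1}$. For large $n_1$ they all lie in $H$ with conditional probability at least $1/2$.

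The initially revealed labels in $\Lambda$ never move forward, and they start with first coordinate at most $\theta^{-1}\log m\le n_1-2$. So they also end in $H$. The newly revealed labels are vacancies on the axis behind the tracer, and only the one at $-e_1$ lies outside $H$. The final state is therefore clear. ∎

*Proof of Proposition 2.2(3).* For $\theta\in(0,1]$, let
$$\Psi_t=\mathrm e^{\theta\ell\cdot X_t}\big(1+W_\theta(\zeta_t)\big).$$
This is the sum of $\mathrm e^{\theta\ell\cdot x}$ over the positions $x$, in the fixed frame, of the tracer and the revealed labels.

A label that is not adjacent to the tracer jumps symmetrically, so its term grows at relative rate at most $C\theta^2$. The labels adjacent to the tracer and the effective attempts together contribute a drift of at most $C\omega\,\mathrm e^{\theta\ell\cdot X_t}$. It follows that
$$\Psi_{T_u}\exp\Big(-C\theta^2u-C\int_0^u\frac{du'}{1+W_\theta(\zeta_{T_{u'}})}\Big)$$
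is a non-negative supermartingale with initial value at most $2$. Here $C$ does not depend on $\theta$.

By Markov's inequality and part 1, with overwhelming probability
$$C\int_0^n\frac{du}{1+W_\theta(\zeta_{T_u})}\ge c\theta n-C\theta^2n-\sqrt n.$$
Fix $\theta$ small, and then $m$ large. We conclude that, with overwhelming probability,
$$\text{at least }c'n\text{ of the first }n\text{ unit clock intervals contain a time with }W_\theta\le m.\tag{6.1}$$
The claim follows from Lemmas 6.1 and 6.2 and Remark 5.3. ∎

We finish with the remaining assertion of Theorem 1.1.

**Lemma 6.3.** *If all rates $q(e)$ are positive, then $\mathcal X$ is non-degenerate.*

*Proof.* Work in Regime I with $G=X$. Fix $x\ne0$ and $e\in\mathcal U$ with $x\cdot e\ne0$. Let $S$ be the first time in $[L-2,L-1)$ at which $W_\theta\le m$, with $S=\infty$ if there is none. By (6.1) and $P(R=\infty)\ge1/2$, there are infinitely many $L$ for which $P(S<\infty,\ R>S)\ge c$.

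Given the history up to $S<\infty$, each of the two events
$$\{L\text{ is clear},\ X_L=X_S\},\qquad\{L\text{ is clear},\ X_L=X_S+e\}$$
has probability at least $c$. For the first event this is Lemma 6.1. For the second, cut $[S,L]$ into three equal parts.

- In the first part, use Lemma 6.1 to reach a clear state with $W_{2\theta}\le1$.
- In the second, require a single attempt, of type $(e,0)$, with no earlier ring at $e$. Require also that $W_{2\theta}$ end below a large constant. This is possible by Markov's inequality, since its mean stays bounded.
- In the third, use Lemma 6.1 with $2\theta$ in place of $\theta$.

If $L$ is clear, then $\tau=L$ with conditional probability at least $1/2$. Also $P(L-2\le R\le L)=O(L^{-\infty})$. Using $a^2+(a+b)^2\ge b^2/2$, we obtain
$$\hat E\big[(x\cdot(X_\tau-z_L\sigma))^2\big]\ge c\,(x\cdot e)^2-O(L^{-\infty}).$$
Thus $x\cdot\Sigma_Lx\ge c_x/L$ for infinitely many $L$. Since $\Sigma=\Sigma_L+O(L^{-\infty})$, it follows that $x\cdot\Sigma x>0$. ∎
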